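\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\DeclareMathOperator{\iocp}{iocp}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\FRAC}{FRAC}
\DeclareMathOperator{\dist}{dist}
\def\cli{\textsc{Maximum Clique}}
\def\mis{\textsc{Maximum Independent Set}}

\title{Maximum Clique on Disk and Ball Graphs:\\
An $n^{O(\log n)}$ Algorithm and a Dichotomy on the Radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic $n^{O(\log n)}$-time algorithm for \cli{} on disk graphs and on unit ball graphs in $\mathbb R^3$. It needs no geometric representation. It follows from an algorithm with the same running time for \mis{} on all graphs in which no two odd cycles are disjoint and non-adjacent. The main tool is a linear program whose points can be rounded to independent sets without any loss. If an optimum solution violates one of its inequalities, then this inequality identifies a set of vertices whose deletion preserves the optimum and shrinks the integrality gap by a constant factor.

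We also show that in $\mathbb R^3$ the assumption of equal radii cannot be relaxed at all: for any two distinct radii, however close, \cli{} is NP-hard on balls having only these two radii. This contrasts with the plane, where any constant number of radii is known to be tractable.
\end{abstract}

\section{Introduction}

A \emph{disk graph} is the intersection graph of closed disks in the plane, and a \emph{ball graph} is the intersection graph of closed balls in $\mathbb R^3$. The word \emph{unit} indicates that all radii are equal. A clique in a unit ball graph corresponds to a set of points of bounded diameter. The complexity of \cli{} on disk graphs and on unit ball graphs is a long-standing question of computational geometry. This paper bounds that complexity and determines which sets of radii make the three-dimensional problem NP-hard.

\paragraph*{Previous results.}
Clark, Colbourn and Johnson~\cite{CCJ} solved \cli{} on unit disk graphs in polynomial time, and Raghavan and Spinrad~\cite{RS} removed the need for a representation. Keil and Mondal~\cite{KM} handled disks with $k$ distinct radii in time $n^{2k+O(1)}$. They also handled balls with a constant number of radii whose centers lie on a constant number of parallel planes.

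For arbitrary disks and for unit balls, the best published exact algorithm we know of is that of Bonamy et al.~\cite{B+}, which takes time $2^{\tilde O(n^{2/3})}$. Let $\iocp(H)$ be the largest number of odd cycles of $H$ that are pairwise disjoint and have no edges between them. Their algorithm and their approximation scheme rest on the following fact.

\begin{theorem}[Bonamy et al.~\cite{B+}, Theorems 1 and 2]\label{thm:obstruction}
If $G$ is a disk graph or a unit ball graph, then $\iocp(\overline G)\leqslant 1$.
\end{theorem}

They proposed \mis{} on graphs with $\iocp\leqslant1$ as the problem to understand next, and it was still recorded as open in~\cite{Shi}. Dvo\v r\'ak and Pek\'arek~\cite{DP} gave a QPTAS for it. Faster approximations for disks appear in~\cite{Gao}. Exact algorithms are known under related hypotheses: polynomial time when there are few disjoint odd cycles~\cite{AWZ,FJWY}, and time $n^{O(\log n)}$ when there are few pairwise non-adjacent models of a fixed planar minor~\cite{CRT}. Neither hypothesis covers complements of disk graphs.

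On the negative side, \cli{} is NP-hard on ball graphs with radii in $[1,1+\varepsilon]$~\cite{B+}. That reduction uses an unbounded number of distinct radii.

\paragraph*{Our results.}
The obstruction of Theorem~\ref{thm:obstruction} is by itself enough for an exact algorithm.

\begin{theorem}\label{thm:main}
\mis{} can be solved deterministically in time $n^{O(\log n)}$ on $n$-vertex graphs $H$ with $\iocp(H)\leqslant1$. With positive integer weights of sum $W$, the running time is $W^{O(\log W)}$.
\end{theorem}

Applying it to the complement gives the following.

\begin{theorem}\label{thm:geometric}
\cli{} can be solved deterministically in time $n^{O(\log n)}$ on disk graphs and on unit ball graphs, given only the graph.
\end{theorem}

So neither problem is NP-hard, unless all of NP can be solved in time $n^{O(\log n)}$. We do not obtain a polynomial-time algorithm. Our second result shows that, in three dimensions, a single additional radius is enough for hardness.

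\begin{theorem}\label{thm:hard}
For every fixed $\rho\in(0,1)$, \cli{} is NP-hard on intersection graphs of balls in $\mathbb R^3$ with radii $1$ and $\rho$. For rational $\rho$ this holds even if the balls are given.
\end{theorem}

Together, the two theorems classify ball graphs by their set $S$ of allowed radii. The problem is solvable in time $n^{O(\log n)}$ if $|S|=1$, and is NP-hard if $|S|\geqslant2$. In particular, the theorem of Keil and Mondal for disks does not extend to arbitrary balls in $\mathbb R^3$ unless $\mathrm P=\mathrm{NP}$.

We now outline the proofs.

\paragraph*{Odd cycles account for the gap.}
We measure an instance by the difference between its fractional and its integral independence number. When $\iocp\leqslant1$, a fractional packing of odd cycles accounts for a constant fraction of this gap. Deleting vertices that meet many cycles of the packing therefore reduces the gap by a constant factor, as long as the optimum is preserved.

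\paragraph*{A linear program with lossless rounding.}
Call a walk \emph{heavy} if its vertices in even positions have neighbors in many cycles of the packing. If an optimum solution contains all these vertices, we can delete their neighbors and make progress. Otherwise the solution satisfies a linear inequality attached to the walk. The key step is to show that any fractional point satisfying all these inequalities can be rounded without loss. The ellipsoid method then either solves the instance or lists polynomially many walks, one of which makes progress.

\paragraph*{Two radii.}
We place the centers of the unit balls on a thin band, where they realize complements of long parallel paths. The band is curved so that a ball of radius $\rho$ is almost tangent to the unit balls along a whole segment across the band. Such a ball can then be attached to any chosen set of paths.

\paragraph*{Ideas from elsewhere.}
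Branching on the gap of the linear relaxation comes from parameterized algorithms for \textsc{Vertex Cover}~\cite{LNRRS}. Branching on objects with large neighborhoods is common in quasi-polynomial algorithms; see~\cite{FH,CRT}. We use the description of independent sets by edge slacks from~\cite{CFHJW}, region growing~\cite{GVY}, and the round-or-cut method~\cite{CFLP}. Lemmas~\ref{lem:round} and~\ref{lem:trees} adapt the analysis of shortest odd cycles in~\cite{B+,DP}. Proving hardness through complements of even subdivisions is the approach taken in~\cite{B+}.

\paragraph*{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:packing} relates the gap to odd cycle packings, and Section~\ref{sec:heavy} proves the rounding theorem. Section~\ref{sec:algo} proves Theorem~\ref{thm:main}, and Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. Section~\ref{sec:remarks} lists open problems.

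\section{Preliminaries}\label{sec:prelim}

\paragraph*{Graph notation.}
Let $H=(V,E)$ be a graph with positive integer vertex weights $w$, and let $W=w(V)$, so that $W\geqslant n$. We write $\alpha(H)$ for the maximum weight of an independent set. For $X\subseteq V$, the set $N(X)$ consists of all vertices with a neighbor in $X$; it may intersect $X$. We write $a^+=\max(a,0)$.

The \emph{double cover} of $H$ has two vertices $v^0,v^1$ for each $v\in V$, and the edges $u^0v^1$ and $u^1v^0$ for each $uv\in E$. Its $v^0$--$v^1$ walks correspond to odd closed walks through $v$. Hence a shortest odd cycle, for nonnegative edge lengths, can be found in polynomial time.

\paragraph*{The linear relaxation.}
For $x\in\mathbb R^V$, the \emph{slack} of an edge $uv$ is $y_{uv}=1-x_u-x_v$. The slack $y(C)$ of a cycle is the sum of the slacks of its edges. Let $\FRAC(H)$ be the set of $x\in[0,1]^V$ with $y\geqslant0$. Let $\alpha^*(H)$ be the maximum of $w\cdot x$ over $\FRAC(H)$, and let
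\[
\gap(H)=\alpha^*(H)-\alpha(H).
\]

We call $H$ \emph{balanced} if there is $\lambda\in\mathbb R_{\geqslant0}^E$ with $\sum_{e\ni v}\lambda_e=w_v$ for every $v$. In that case every $x\in\mathbb R^V$ satisfies
\begin{equation}\label{eq:slack}
w\cdot x=W/2-\sum_{e}\lambda_ey_e .
\end{equation}
In particular $\alpha^*(H)=W/2$. Moreover, an independent set has weight $W/2$ minus the $\lambda$-weight of the edges with no end in it.

\begin{theorem}[Nemhauser and Trotter~\cite{NT}]\label{thm:nt}
In polynomial time one can find an optimum $x\in\FRAC(H)$ with values in $\{0,\frac12,1\}$. If $V_0,V_{1/2},V_1$ are its level sets, then $\alpha(H)=w(V_1)+\alpha(H[V_{1/2}])$.
\end{theorem}

Note that $N(V_1)\subseteq V_0$. By complementary slackness, $H[V_{1/2}]$ is balanced and $\alpha^*(H[V_0\cup V_1])=w(V_1)$. Thus passing to $H[V_{1/2}]$ preserves the gap, and the gap is a multiple of $\frac12$.

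\paragraph*{The ellipsoid method.}
We use the following standard facts~\cite[Chapter~6]{GLS}. Suppose that a polyhedron is described by inequalities of polynomial encoding length and is given by a separation oracle. Then, with polynomially many oracle calls, one can find a point in it or conclude that the inequalities returned so far are inconsistent. One can also optimize over it and find an optimum dual solution of polynomial support.

\section{The gap and odd cycle packings}\label{sec:packing}

We first round points whose odd cycles all have large slack.

\begin{lemma}\label{lem:round}
Let $\iocp(H)\leqslant1$ and $\lambda\in\mathbb R^E_{\geqslant0}$. Let $x\in\mathbb R^V$ satisfy $y\geqslant0$ and $y(C)\geqslant L>0$ for every odd cycle $C$. In polynomial time one can find an independent set $J$ such that the edges with no end in $J$ have $\lambda$-weight at most $\frac{180}{L}\sum_e\lambda_ey_e$.
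\end{lemma}

\begin{proof}
Put $\psi_v=(x_v-\frac12)/L$ and $s_{uv}=-\psi_u-\psi_v=y_{uv}/L$. Let $S=\sum_e\lambda_es_e$. All vertices start \emph{undecided}, and each is eventually \emph{selected} or \emph{discarded}.

A \emph{threshold step} takes a number $r>0$ and a function $f$ on the undecided vertices, with $f_u+f_v\leqslant0$ on every edge between them. It picks $\tau\in(0,r)$, selects the vertices with $f>\tau$, and discards those with $f<-\tau$. Every undecided neighbor of a selected vertex is discarded, and every vertex with $|f|\geqslant r$ is decided.

An edge between undecided vertices is \emph{lost} in this step if one end is discarded and the other is not selected. If $f_u\leqslant f_v$, the edge $uv$ is lost only for $\tau\in[f_v,-f_u)$. By averaging, some $\tau$ loses $\lambda$-weight at most
\[
\frac1r\sum_{uv}\lambda_{uv}(-f_u-f_v),
\]
and we use the best $\tau$.

First apply a step to $\psi$ with $r=\frac1{100}$. This loses at most $100S$. In the graph $H_1$ on the remaining undecided vertices, $|\psi|\leqslant\frac1{100}$ and $s\leqslant\frac1{50}$.

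Suppose that $H_1$ is not bipartite. Let $C$ be a shortest odd cycle of $H_1$ for the lengths $s$, and let $\Lambda\geqslant1$ be its length. Partition $V(C)$ into at most two paths, each of length at most $\Lambda/2$. Let $Q$ be one of them. Lift $Q$ to a path in the double cover of $H_1$, and let $d$ denote the distance from this lift.

For any vertex $v$, shortest paths from the lift to $v^0$ and to $v^1$, together with a subpath of $Q$, give an odd closed walk in $H_1$. Hence
\[
d(v^0)+d(v^1)\geqslant\Lambda-\Lambda/2\geqslant\tfrac12 .
\]
Define
\[
\varphi_v=\left(\tfrac15-d(v^0)\right)^+-\left(\tfrac15-d(v^1)\right)^+
\qquad\text{and}\qquad f=2\psi+\varphi .
\]
The triangle inequality gives $|\varphi_u+\varphi_v|\leqslant2s_{uv}$ on every edge of $H_1$. Therefore $-4s_{uv}\leqslant f_u+f_v\leqslant0$.

Let $v\in V(H_1)$ lie on $Q$ or have a neighbor on $Q$. Then one of $d(v^0),d(v^1)$ is at most $\frac1{50}$, so the other exceeds $\frac15$. Thus $|f_v|\geqslant\frac15-\frac1{50}-\frac1{50}>\frac1{10}$. A step with $f$ and $r=\frac1{10}$ decides all such vertices and loses at most $40S$. We apply this step for both paths, restricting the second function to the vertices that are still undecided.

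The remaining undecided vertices are outside $C$ and have no neighbor on $C$. They induce a bipartite graph, because $\iocp(H)\leqslant1$. Select one of its sides, which covers all its edges. If $H_1$ was bipartite, we do this directly on $H_1$.

The selected vertices form an independent set $J$. An edge with no end in $J$ was lost at the first step that decided one of its ends. The total loss is at most $180S$.
\end{proof}

\begin{corollary}\label{cor:round}
Let $\iocp(H)\leqslant1$, and let $x\in\FRAC(H)$ satisfy $y(C)\geqslant L>0$ for every odd cycle $C$. In polynomial time one can find an independent set $J$ with
\[
\alpha^*(H)-w(J)\leqslant\frac{180}{L}\bigl(\alpha^*(H)-w\cdot x\bigr).
\]
\end{corollary}

\begin{proof}
Take the partition of Theorem~\ref{thm:nt}. Apply Lemma~\ref{lem:round} to the balanced graph $H[V_{1/2}]$, and add $V_1$ to the result. The vertices of $V_0\cup V_1$ contribute at most $w(V_1)$ to $w\cdot x$. The bound now follows from~\eqref{eq:slack}.
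\end{proof}

The next lemma provides our measure of progress.

\begin{lemma}\label{lem:packing}
Let $H$ be balanced with $\iocp(H)\leqslant1$. In polynomial time one can find either a maximum-weight independent set, or a probability distribution $\pi$ on odd cycles such that every $D\subseteq V$ satisfies
\[
\alpha^*(H-D)\leqslant\alpha^*(H)-\frac{\gap(H)}{180}\,\Pr_{C\sim\pi}[C\text{ meets }D].
\]
If $\gap(H)=0$, the first outcome occurs.
\end{lemma}

\begin{proof}
Maximize $w\cdot x$ over all $x\in\mathbb R^V$ such that $y\geqslant0$ and $\sum_{v\in C}x_v\leqslant(|C|-1)/2$ for every odd cycle $C$. The latter inequality is equivalent to $y(C)\geqslant1$, so it can be separated in polynomial time. The program is feasible, and it is bounded by~\eqref{eq:slack}.

The variables have no sign constraints. So an optimum dual solution consists of numbers $\kappa_e,\mu_C\geqslant0$ with
\begin{equation}\label{eq:dual}
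w_v=\sum_{e\ni v}\kappa_e+\sum_{C\ni v}\mu_C\qquad\text{for all }v\in V.
\end{equation}
Let $\nu=\sum_C\mu_C$. Summing~\eqref{eq:dual} over $v$ gives $\sum_e\kappa_e+\sum_C\mu_C|C|/2=W/2$. Hence the optimum value is $W/2-\nu/2$. This value is at least $\alpha(H)$, so $\nu\leqslant2\gap(H)$.

By~\eqref{eq:slack}, an optimum $x$ has $\sum_e\lambda_ey_e=\nu/2$. Lemma~\ref{lem:round} with $L=1$ gives an independent set of weight at least $W/2-90\nu$. If $\nu=0$, this set is optimal. Otherwise $\gap(H)\leqslant90\nu$, and we put $\pi=\mu/\nu$.

Let $x'\in\FRAC(H)$ vanish on $D$. Its sum over an odd cycle $C$ is at most $|C|/2$. If $C$ meets $D$, the sum is at most $(|C|-1)/2$, since $C$ minus a vertex has a perfect matching. By~\eqref{eq:dual},
\[
w\cdot x'\leqslant\frac W2-\frac\nu2\Pr_{C\sim\pi}[C\text{ meets }D].\qedhere
\]
\end{proof}

\section{Heavy walks and lossless rounding}\label{sec:heavy}

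In this section $\iocp(H)\leqslant1$, and $\pi$ is an explicitly given probability distribution on odd cycles of $H$. For $X\subseteq V$, let
\[
h(X)=\Pr_{C\sim\pi}[C\text{ meets }N(X)].
\]
The function $h$ is monotone and subadditive. Any two odd cycles share a vertex or are joined by an edge, so
\begin{equation}\label{eq:h}
h(X)=1\quad\text{whenever $H[X]$ is not bipartite.}
\end{equation}

\subsection{The inequalities}

An \emph{even walk} is a walk $P=b_0a_1b_1\cdots a_pb_p$ with $p\geqslant0$. We put $B(P)=\{b_0,\dots,b_p\}$, and for a point $x$ we put
\[
\ell(P)=\sum_{i=1}^py_{a_ib_i}.
\]
Thus only every second edge is counted. Fix $\delta=1/11000$. The walk $P$ is \emph{heavy} if $h(B(P))\geqslant\delta$. Its \emph{walk inequality} is the linear inequality
\[
x_{b_0}\leqslant\ell(P).
\]

\begin{lemma}\label{lem:valid}
If the indicator vector of an independent set $I$ violates the walk inequality of $P$, then $B(P)\subseteq I$.
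\end{lemma}

\begin{proof}
We have $b_0\in I$ and $y_{a_ib_i}=0$ for every $i$. If $b_{i-1}\in I$, then $a_i\notin I$, and $y_{a_ib_i}=0$ forces $b_i\in I$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $x\in\FRAC(H)$, and let $P$ be an even walk with $x_b\geqslant t>0$ for all $b\in B(P)$. If $h(B(P))\geqslant\delta(1+\ell(P)/t)$, then one can find in polynomial time a heavy subwalk of $P$ whose walk inequality is violated by $x$.
\end{lemma}

\begin{proof}
Cut $P$ greedily into pieces $b_i\cdots b_j$. Each piece is as long as possible subject to $\ell<t$, and the next piece starts at $b_{j+1}$. Every piece except the last has $\ell$-length at least $t$ once the edge $a_{j+1}b_{j+1}$ is added to it. So there are at most $1+\ell(P)/t$ pieces. By subadditivity, one of them is heavy. Its first vertex has value at least $t$, while its $\ell$-length is less than $t$.
\end{proof}

\subsection{A lemma on trees}

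A \emph{root path} of a rooted tree is a path in the tree that starts at the root.

\begin{lemma}\label{lem:trees}
Let $T_1,\dots,T_q$ be rooted trees that are subgraphs of $H$, not necessarily disjoint. In polynomial time one can find either
\begin{itemize}
\item at most ten root paths whose vertices together induce a non-bipartite graph, or
\item three families of trees that together contain every $T_i$, such that the vertices of each family induce a bipartite graph.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d_i(v)$ be the depth of $v$ in $T_i$. We build a multigraph $\Gamma$ whose nodes are the trees. Its edges, called \emph{links}, carry parities.
\begin{itemize}
\item A vertex $v\in T_i\cap T_j$ with $i\neq j$ gives a link of parity $d_i(v)+d_j(v)$.
\item An edge $uv$ of $H$ with $u\in T_i$ and $v\in T_j$ gives a link of parity $d_i(u)+d_j(v)+1$. This link is a loop if $i=j$.
\end{itemize}
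Each link corresponds to a walk between the two roots. This walk has the parity of the link, and its vertices lie on two root paths.

Call a cycle of $\Gamma$ \emph{odd} if its parities have odd sum. A family of trees that contains no odd cycle of $\Gamma$ induces a bipartite graph. Indeed, we can choose $c_i\in\mathbb Z_2$ so that $c_i+c_j$ is the parity of every link between $T_i$ and $T_j$. Coloring $v\in T_i$ with $c_i+d_i(v)$ is then consistent and proper.

If $\Gamma$ has no odd cycle, we are done. Otherwise let $Z$ be an odd cycle of $\Gamma$ with the least number $s$ of links. If $s\leqslant5$, then $Z$ gives an odd closed walk whose vertices lie on at most ten root paths.

Suppose that $s\geqslant6$. Split the nodes of $Z$ into two paths with at most $\lceil s/2\rceil$ nodes each. Each of the first two families consists of one of these paths and all trees linked to it. Such a family has a spanning tree in $\Gamma$ whose paths have at most $\lceil s/2\rceil+2<s$ nodes. By the choice of $Z$, all its fundamental cycles are even, so it contains no odd cycle of $\Gamma$.

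The third family consists of the remaining trees. They are disjoint from the trees of $Z$ and have no edges to them. The trees of $Z$ induce a non-bipartite graph and $\iocp(H)\leqslant1$, so the third family induces a bipartite graph.
\end{proof}

\subsection{The rounding theorem}

\begin{theorem}\label{thm:rounding}
Given $x\in\FRAC(H)$, one can find either an independent set of weight at least $w\cdot x$, or a heavy walk with at most $2n$ edges whose walk inequality is violated by $x$. The running time is polynomial in $W$ and in the encoding lengths of $x$ and $\pi$.
\end{theorem}

Since this holds for all positive integer weights, every point of $\FRAC(H)$ that satisfies the inequalities of all heavy walks lies in the stable set polytope of $H$.

\begin{proof}
We stop as soon as Lemma~\ref{lem:split} yields a violated inequality. We maintain an independent set $J$ with
\begin{equation}\label{eq:inv}
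\{v:x_v>\tfrac{11}{12}\}\subseteq J\subseteq\{v:x_v\geqslant\tfrac1{12}\},
\end{equation}
starting with the set on the left. Each iteration either finishes or increases $w(J)$, so there are at most $W+1$ iterations.

\paragraph*{Comparing $x$ with $J$.}
Let $O=V\setminus J$. Put $z_b=x_b$ for $b\in O$, and $z_a=1-x_a$ for $a\in J$. An edge $ab$ with $a\in J$ and $b\in O$ has $y_{ab}=z_a-z_b\geqslant0$.

Consider numbers $\lambda_{ab}\geqslant0$ on the edges between $J$ and $O$ such that
\[
u_v:=w_v-\sum_{e\ni v}\lambda_e\geqslant0\qquad\text{for all }v\in V.
\]
Among them, choose by linear programming one that minimizes
\[
m:=\sum_{b\in O}u_bz_b .
\]
For every $\zeta\in\mathbb R^V$ we have
\begin{equation}\label{eq:F}
F(\zeta):=\sum_{b\in O}w_b\zeta_b-\sum_{a\in J}w_a\zeta_a
=\sum_{b\in O}u_b\zeta_b-\sum_{a\in J}u_a\zeta_a-\sum_{ab}\lambda_{ab}(\zeta_a-\zeta_b).
\end{equation}
Let $c=\sum_{a\in J}u_az_a+\sum_{ab}\lambda_{ab}y_{ab}\geqslant0$. Then
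\[
w\cdot x-w(J)=F(z)=m-c .
\]
If $m\leqslant c$, we return $J$. Assume from now on that $m>c$.

Define a digraph on $V$ as follows. For each edge $ab$ with $a\in J$ and $b\in O$, add an arc $b\to a$ of length $0$. If $\lambda_{ab}>0$, also add an arc $a\to b$ of length $y_{ab}$. A \emph{source} is a vertex $b\in O$ with $u_bz_b>0$.

\begin{claim}\label{clm:reach}
If $v$ is reachable from a source $b$, then $z_v\geqslant z_b$. If moreover $v\in J$, then $u_v=0$.
\end{claim}

\begin{proof}
Take a directed path from $b$ to $v\neq b$. Increase $\lambda$ by a small $\varepsilon>0$ on its arcs from $O$ to $J$, and decrease $\lambda$ by $\varepsilon$ on its other arcs. This lowers $u_b$ by $\varepsilon$ and changes $u$ only at $b$ and $v$.

If $v\in O$, then $u_v$ rises by $\varepsilon$. The change is feasible, so the minimality of $m$ gives $z_v\geqslant z_b$. If $v\in J$, then $u_v$ drops by $\varepsilon$ and $m$ decreases. The change must therefore be infeasible, which means $u_v=0$. In that case $z_v$ is at least the value of $z$ at the preceding vertex of the path, and this value is at least $z_b$.
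\end{proof}

\paragraph*{Case 1: the sources with $z_b\geqslant\frac1{12}$ contribute at least $m/2$ to $m$.}
We will improve $J$. Let $A\subseteq J$ and $B\subseteq O$ consist of the vertices reachable from these sources, and let $H'=H[A\cup B]$.

We have $N(B)\cap J\subseteq A$, and every edge with $\lambda_{ab}>0$ has both ends or neither end in $A\cup B$. By Claim~\ref{clm:reach}, $u=0$ on $A$ and $z\geqslant\frac1{12}$ on $A\cup B$. With~\eqref{eq:inv}, this gives $x\geqslant\frac1{12}$ on $A\cup B$ and $x\leqslant\frac{11}{12}$ on $A$.

Applying~\eqref{eq:F} to the indicator vector of $A\cup B$ gives
\[
w(B)-w(A)=\sum_{b\in B}u_b\geqslant m/2 .
\]
The all-$\frac12$ vector lies in $\FRAC(H')$, so
\[
g:=\alpha^*(H')-w(A)\geqslant m/4>0 .
\]
Let $x'$ be the restriction of $x$ to $H'$. Apply~\eqref{eq:F} to the vector that equals $z$ on $A\cup B$ and is zero elsewhere. This gives $w\cdot x'-w(A)\geqslant-c>-4g$. Hence
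\[
\alpha^*(H')-w\cdot x'<5g .
\]

Suppose that $H'$ has an odd cycle $C$ with $y(C)<900$. Going twice around $C$ gives an even walk $P$ with $B(P)=V(C)$ and $\ell(P)=y(C)$. By~\eqref{eq:h},
\[
h(B(P))=1>\delta(1+12\cdot900).
\]
So Lemma~\ref{lem:split} with $t=\frac1{12}$ yields a violated inequality.

Otherwise Corollary~\ref{cor:round} with $L=900$ gives an independent set $J'$ of $H'$ with $\alpha^*(H')-w(J')<g$. That is, $w(J')>w(A)$. The set $(J\setminus A)\cup J'$ is independent, satisfies~\eqref{eq:inv}, and is heavier than $J$. We start a new iteration with it.

\paragraph*{Case 2: the sources with $z_b<\frac1{12}$ contribute more than $m/2$ to $m$.}
We will finish by amplifying the contribution of these sources. For each of them, let $T_b$ be a shortest-path tree rooted at $b$ that spans the vertices at directed distance at most $12z_b$ from $b$. Note that $12z_b<1$.

Consider a root path $b=b_0,a_1,b_1,a_2,\dots$ of $T_b$. Its length is the sum of $y_{a_ib_i}$ over its edges $a_ib_i$. Its vertices are covered by at most two even walks.
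\begin{itemize}
\item The first is $b_0a_1b_1\cdots$, up to the last vertex in $O$. It has $\ell\leqslant12z_b$, and by Claim~\ref{clm:reach} every $b_i$ has $x_{b_i}\geqslant z_b$.
\item The second starts at the last vertex $a_p\in J$ and runs backwards: $a_pb_{p-1}a_{p-1}\cdots b_1a_1$. Its counted edges are again edges $a_ib_i$, so it has $\ell<1$. By~\eqref{eq:inv}, every $a_i$ has $x_{a_i}\geqslant\frac1{12}$.
\end{itemize}
For both walks, Lemma~\ref{lem:split} applies with $\ell/t\leqslant12$. So it yields a violated inequality whenever $h(B(P))\geqslant13\delta$ for one of them.

Apply Lemma~\ref{lem:trees} to the trees $T_b$. In its first outcome, by~\eqref{eq:h}, one of at most twenty such even walks has $h(B(P))\geqslant\frac1{20}>13\delta$, and we stop.

In its second outcome, fix a proper $2$-coloring of the graph induced by each of the three families. Split each family in two according to the color of the root. One of the six resulting families has a set $R$ of roots with
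\[
\sum_{b\in R}u_bz_b\geqslant m/12 .
\]
In each tree the vertices of $O$ have even depth. So the vertices of $O$ in the trees rooted in $R$ all have the same color, and form an independent set. Define
\[
\zeta_v=\max_{b\in R}\bigl(12z_b-\dist(b,v)\bigr)^+\in[0,1).
\]
This function vanishes outside the trees rooted in $R$. For an edge $ab$ with $a\in J$ and $b\in O$, we have $\zeta_a\geqslant\zeta_b$. If $\lambda_{ab}>0$, we also have $\zeta_a-\zeta_b\leqslant y_{ab}$. Claim~\ref{clm:reach} gives $u_a\zeta_a=0$ for all $a\in J$. Hence~\eqref{eq:F} yields
\[
F(\zeta)\geqslant12\sum_{b\in R}u_bz_b-\sum_{ab}\lambda_{ab}y_{ab}\geqslant m-c .
\]

For $t\in[0,1)$, let $J_t$ be the symmetric difference of $J$ and $\{v:\zeta_v>t\}$. The added vertices are pairwise non-adjacent, and all their neighbors in $J$ are removed. So $J_t$ is independent. Finally,
\[
\int_0^1w(J_t)\,dt=w(J)+F(\zeta)\geqslant w(J)+m-c=w\cdot x .
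\]
There are at most $n+1$ distinct sets $J_t$, and we return the heaviest.

Every walk used above lies on a path or goes twice around a cycle, so it has at most $2n$ edges.
\end{proof}

\section{The algorithm}\label{sec:algo}

The two preceding sections combine into a single branching step.

\begin{lemma}\label{lem:branch}
Let $H$ be balanced with $\iocp(H)\leqslant1$. In time $W^{O(1)}$ one can compute an independent set $J$ and a list of vertex sets such that at least one of the following holds:
\begin{enumerate}
\item $w(J)=\alpha(H)$;
\item some listed set $D$ satisfies $\alpha(H-D)=\alpha(H)$ and
\[
\gap(H-D)\leqslant(1-\delta/180)\gap(H).
\]
\end{enumerate}
If $\gap(H)=0$, then the first statement holds.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:packing}. If it returns an optimum solution, we are done. Otherwise define heavy walks with respect to its distribution $\pi$.

For each integer $\tau\in[0,W]$, run the ellipsoid method on the following system:
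\begin{itemize}
\item $x\in\FRAC(H)$ and $w\cdot x\geqslant\tau$;
\item the walk inequalities of all heavy walks with at most $2n$ edges.
\end{itemize}
At a queried point, check the first item directly. If it holds, call Theorem~\ref{thm:rounding}. If that returns an independent set, record the set and end the run for this $\tau$. Otherwise return the violated inequality and record its walk.

A run that finds no independent set ends after polynomially many calls. At that point its recorded walk inequalities are inconsistent with the first item. Let $J$ be the heaviest recorded independent set, and list the set $N(B(P))$ for every recorded walk $P$.

Let $I$ be an optimum solution, and consider the run with $\tau=\alpha(H)$. If it records an independent set, then $J$ is optimal. Otherwise the indicator vector of $I$, which satisfies the first item, violates the inequality of some recorded walk $P$.

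By Lemma~\ref{lem:valid}, $B(P)\subseteq I$. So $I$ avoids $D=N(B(P))$, and $\alpha(H-D)=\alpha(H)$. Since $P$ is heavy, a cycle drawn from $\pi$ meets $D$ with probability at least $\delta$. Lemma~\ref{lem:packing} now gives $\alpha^*(H-D)\leqslant\alpha^*(H)-\delta\gap(H)/180$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We describe a recursive procedure with a depth budget $d$. It first uses Theorem~\ref{thm:nt} to set $V_1$ aside and pass to a balanced induced subgraph with the same gap. It then applies Lemma~\ref{lem:branch}. If $d>0$, it calls itself with budget $d-1$ on the graph obtained by deleting each listed set. It returns the best solution found, together with $V_1$. Every graph in the recursion is an induced subgraph of the input, and so has $\iocp\leqslant1$.

By induction on $d$, the result is optimal whenever
\[
(1-\delta/180)^d\gap(H)<\tfrac12 .
\]
For $d=0$ this condition forces $\gap(H)=0$, since the gap is a multiple of $\frac12$. The inductive step is Lemma~\ref{lem:branch}.

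Initially the gap is at most $W$, so a budget $d=O(\log W)$ suffices. Each call takes time $W^{O(1)}$ and makes $W^{O(1)}$ recursive calls. The total time is $W^{O(\log W)}$.
\end{proof}

Theorem~\ref{thm:geometric} follows from Theorems~\ref{thm:obstruction} and~\ref{thm:main}.

\section{Balls of two sizes}\label{sec:hard}

An \emph{even subdivision} of a graph $F$ replaces each edge by a path with an even number of inner vertices. Subdividing an edge twice increases the independence number by exactly one~\cite{Poljak}. Since \mis{} is NP-hard, the next lemma implies Theorem~\ref{thm:hard}.

\begin{lemma}\label{lem:two}
Fix $\rho\in(0,1)$. Given a sufficiently large graph $F$, one can construct in polynomial time an even subdivision of $F$ whose complement is the intersection graph of balls with radii $1$ and $\rho$. If $\rho$ is rational, one can also construct the balls, with rational centers.
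\end{lemma}

\begin{proof}
Let $F$ have vertices $1,\dots,N$ and edges $e_1,\dots,e_M$, and let $q=N+M$. Set $\omega=q^{-6}$ and $\sigma=q^{-8}$. We will use that
\begin{equation}\label{eq:scales}
\omega^3=o(\sigma^2)\qquad\text{and}\qquad\sigma^2=o\bigl((\omega/q)^2\bigr).
\end{equation}
Asymptotic notation refers to $q\to\infty$, with constants depending on $\rho$.

\paragraph*{The construction.}
Let $R(t)=1+\rho\cos t$. Thus $R\geqslant1-\rho>0$ and $R(t)+R(t+\pi)=2$. For a longitude $t$, a latitude $s$ and an offset $\kappa$, define
\[
p(t,s,\kappa)=(r\cos t,\ r\sin t,\ z),\qquad
r=1-\tfrac12R(t)s^2+\kappa,\quad z=R(t)s .
\]
Give vertex $i$ the longitude $t_i=i\omega/q$, and give edge $e_j$ the latitude $s_j=j\omega/q$. All these numbers lie in $(0,\omega]$.

Vertex $i$ is represented by the ball of radius $\rho$ centered at
\[
-\rho'(\cos t_i,\ \sin t_i,\ 0),\qquad\text{where }\rho'=\rho-\tfrac34\sigma^2 .
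\]

For the edge $e_j=ii'$, choose an odd integer $m$ and an arithmetic progression
\[
t_i=\tau_0<\tau_1<\dots<\tau_m=t_{i'}+\pi
\]
with difference $(1+o(1))\sigma$. We subdivide $e_j$ by $m+1$ vertices, numbered $0,\dots,m$ from $i$ to $i'$. Vertex $k$ is represented by the unit ball centered at
\[
p\bigl(\tau_k+k\pi,\ (-1)^ks_j,\ \kappa_k\bigr),\qquad
\kappa_k=\begin{cases}\sigma^2&\text{if }k\in\{0,m\},\\ \sigma^2/2&\text{otherwise.}\end{cases}
\]
Modulo $2\pi$, the first ball has longitude $t_i$ and the last has longitude $t_{i'}$. There are $O(q^9)$ balls in total. We check that two balls are disjoint exactly when they are adjacent in the subdivision.

\paragraph*{Two balls of radius $\rho$.}
Their centers are at distance $O(\omega)$, so they intersect.

\paragraph*{Two unit balls.}
Let their parameters be $(t,s,\kappa)$ and $(t',s',\kappa')$. Let $\Delta\in[0,\pi]$ be the angle between the longitudes $t+\pi$ and $t'$. The distance $d$ between the centers satisfies
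\[
d^2=(r+r')^2-4rr'\sin^2(\Delta/2)+(z-z')^2 .
\]
Here $r,r'=1+O(\omega^2)$ and $z,z'=O(\omega)$. So for a sufficiently large constant $K$, the condition $\Delta\geqslant K\omega$ implies $d^2\leqslant4-\omega^2$, and the balls intersect.

Suppose that $\Delta<K\omega$. Write $R=R(t)$ and $R'=R(t')$, so that $R+R'=2+O(\omega)$. We use the identity
\[
(Rs-R's')^2-(R+R')(Rs^2+R's'^2)=-RR'(s+s')^2 .
\]
It gives
\[
d^2-4=4(\kappa+\kappa')-\Delta^2-RR'(s+s')^2+O(\omega^3).
\]
The first term lies in $[4\sigma^2,8\sigma^2]$.

If $s+s'\neq0$, then $|s+s'|\geqslant\omega/q$, and the balls intersect by~\eqref{eq:scales}. If $s+s'=0$, then the balls belong to the same edge, and their indices $k,l$ have different parities. In that case $\Delta$ is the angle between $\tau_k$ and $\tau_l$. It equals $(1+o(1))\sigma$ if $|k-l|=1$, and is at least $(3-o(1))\sigma$ otherwise. Since $1<4$ and $9>8$, the balls are disjoint exactly when $|k-l|=1$.

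\paragraph*{A unit ball and a ball of radius $\rho$.}
Let the unit ball have parameters $(t,s,\kappa)$, and let the other ball represent vertex $i$. Let $\Delta\in[0,\pi]$ be the angle between $t$ and $t_i$. Now
\[
d^2=(r+\rho')^2-4r\rho'\sin^2(\Delta/2)+z^2 .
\]
As before, the balls intersect if $\Delta\geqslant K\omega$, for $K$ large enough.

Otherwise $R(t)=1+\rho+O(\omega^2)$. The terms $-(1+\rho)R(t)s^2$ and $R(t)^2s^2$ therefore cancel up to $O(\omega^4)$, and
\[
d^2-(1+\rho)^2=2(1+\rho)\left(\kappa-\tfrac34\sigma^2\right)-\rho\Delta^2+O(\omega^3).
\]
This is negative if $\kappa=\sigma^2/2$.

If $\kappa=\sigma^2$, the unit ball is an end of its path. Its longitude is $t_{i''}$, where $i''$ is its neighbor among the vertices of $F$. If $i''=i$, then $\Delta=0$ and the expression is positive. If $i''\neq i$, then $\Delta\geqslant\omega/q$ and the expression is negative by~\eqref{eq:scales}. So the balls are disjoint exactly when $i''=i$.

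All these comparisons hold with a margin $\Omega(\sigma^2)$. Rounding the centers to $O(\log q)$ bits therefore preserves the intersection graph.
\end{proof}

\section{Remarks and further directions}\label{sec:remarks}

Theorem~\ref{thm:main} applies to cliques with polynomially bounded weights in time $n^{O(\log n)}$. For arbitrary positive weights, round them down to multiples of $\varepsilon w_{\max}/n$ and delete the vertices whose weight becomes zero. This gives a deterministic $(1-\varepsilon)$-approximation in time $(n/\varepsilon)^{O(\log(n/\varepsilon))}$.

The algorithm is superpolynomial for one reason only: at each of $O(\log n)$ levels, it guesses one heavy walk from a list of polynomial size.

\begin{problem}
Can \mis{} be solved in polynomial time on graphs with $\iocp\leqslant1$?
\end{problem}

Bonamy et al.~\cite{B+} ask the same question for graphs with no induced disjoint union of an edge and an odd cycle. These graphs have $\iocp\leqslant1$, so Theorem~\ref{thm:main} covers them, but it does not answer that question.

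The subdivisions in Lemma~\ref{lem:two} are long, so the reduction gives no hardness of approximation by a constant factor. With unboundedly many radii, such hardness is known~\cite{B+}.

\begin{problem}
Does \cli{} admit a PTAS on ball graphs with a constant number of distinct radii?
\end{problem}

\end{document}
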